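\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}

\title{Chern--Simons Categories as Drinfeld Centers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
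\newcommand{\g}{\mathfrak{g}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\Vc}{\mathrm{Vec}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\maketitle

\section{Introduction}
Let $R$ be either the field $\CC$ or the commutative dg algebra $\Pi=\CC[u^{\pm1}]$, where $u$ has degree $2$. By a dg category over $R$ we mean a presentable stable $R$-linear $\infty$-category. Thus dg categories over $\Pi$ are $\Z/2$-graded dg categories. Functors between dg categories are $R$-linear and preserve colimits, and ``braided'' means $E_2$. If $\M$ is a finite semisimple category over $\CC$, we write $\M_R$ for its derived category with scalars extended to $R$. We write $\Vc_K^q$ for the pointed braided category of a finite abelian group $K$ with a quadratic form $q$, and $\C(\g,k)$ for the modular category of a simple Lie algebra $\g$ at an integer level $k\geq0$.

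\subsection{Derived fusion categories}
Deshpande \cite{De} proved that for a Heisenberg idempotent $e$ on a unipotent group $G$, the Hecke category $e\D_G(G)$ is the derived category of a modular category. This Hecke category plays the role of the Drinfeld center of the monoidal category $e\D(G)$. Yet the Gauss sum of the modular category can be negative \cite{Da}, in which case it is not the center of any fusion category. This suggests that a modular category which is not a center may become one after passing to derived categories. We will show that this happens for the modular categories of Chern--Simons theory.

Two non-degenerate braided fusion categories $\M,\N$ are Witt equivalent if $\M\boxtimes\N^{\rev}$ is the center of a fusion category \cite{DMNO}. Fusion categories are fully dualizable \cite{DSS}, so a category with trivial Witt class is the value on the circle of a three-dimensional field theory defined down to points. But the categories $\C(\g,k)$ generate a subgroup of infinite rank in the Witt group \cite{DNO}. This is the origin of the question of what Chern--Simons theory assigns to a point \cite{FHLT,He}. Our answer is a monoidal category of the following kind. The terms are explained in \S\ref{centers}.

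\begin{defn}
A \emph{derived fusion category} over $R$ is a nonzero monoidal dg category which is rigid, smooth, proper and separable.
\end{defn}

\subsection{Main Results}
\begin{thm}\label{Main1}
Let $\M$ be a non-degenerate braided fusion category over $\CC$.
\begin{itemize}
\item[(i)] Suppose that the Witt class of $\M$ lies in the subgroup generated by the categories $\C(\g,k)$, their Galois conjugates and the pointed categories. Then there are a derived fusion category $\A$ over $\Pi$ and a braided equivalence $Z(\A)\cong\M_\Pi$.
\item[(ii)] Suppose that $\M$ is Witt equivalent to $\Vc_K^q$, where $|K|^{-1/2}\sum_{z\in K}q(z)$ is a fourth root of unity. Then there are a derived fusion category $\A$ over $\CC$ and a braided equivalence $Z(\A)\cong\M_\CC$.
\end{itemize}
\end{thm}
\noindent Part (i) covers every $\C(\g,k)$, and in particular the Ising and Fibonacci categories. It was asked in \cite[\S6]{DMNO} whether the classes of the $\C(\g,k)$ generate the whole unitary Witt group. Part (ii) covers the modular categories of \cite{De}, by \cite{Da}.

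\begin{thm}\label{Main2}
A derived fusion category $\A$ is a fully dualizable object of the Morita $(\infty,3)$-category of monoidal dg categories over $R$. Moreover, the regular module is a morphism from the unit object to $\A$ in the fully dualizable part.
\end{thm}
\noindent We prove this in \S\ref{pf2}. Under the cobordism hypothesis \cite{Lu1}, the two theorems give a fully extended framed field theory which assigns $\A$ to a point and $\M_R$ to the bounding circle, together with a nonzero topological boundary condition. The cobordism hypothesis is not used in any proof.

We show in \S\ref{witt} that being the center of a derived fusion category depends only on the Witt class. Theorem \ref{Main1} then follows from two constructions. The first is an analogue of $e\D(G)$ in which an elliptic curve replaces the unipotent group.

\begin{thm}\label{Main3}
Let $\Gamma\subset\CC$ be a lattice on which $b(x,y)=\mathrm{Re}(x\bar y)$ is integral. There is a twisted convolution on $\QCoh(\CC/\Gamma)$ which makes it a derived fusion category $\cH_\Gamma$ over $\CC$. Its center is $(\Vc_K^q)_\CC$, where
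$$K=\{z\in\CC\mid 2b(z,\Gamma)\subset\Z\}/\Gamma,\qquad q(z)=e^{-2\pi i|z|^2}.$$
\end{thm}
\noindent We prove this in \S\ref{heis}. The second construction is a flag variety for $\C(\g,k)$. Let $\Lambda$ be the weight lattice and $Q^\vee\subset\Lambda$ the coroot lattice, with long roots of square length $2$. Put $\kappa=k+h^\vee$. Let $\G$ and $\B$ be the ind-completed bounded derived categories of finite-dimensional modules over the quantum group at the corresponding root of unity and over its Borel subalgebra. Tilting modules provide a braided functor $\G\to\C(\g,k)_\CC$.

\begin{thm}\label{Main4}
The category $\A_{\g,k}=\C(\g,k)_\CC\ot_\G\B$ is a derived fusion category over $\CC$. After extension of scalars to $\Pi$, its center is $(\C(\g,k)\boxtimes\Vc_K^q)_\Pi$, where
$$K=\Lambda/\kappa Q^\vee,\qquad q(\lambda)=e^{-\pi i(\lambda,\lambda)/\kappa}.$$
\end{thm}
\noindent Let us explain the idea of the proof. The center is generated by the objects induced from $\A_{\g,k}$, and the endomorphisms of the object $I(\un)$ induced from the unit form the Hochschild homology of $\A_{\g,k}$. In \S\ref{flag} we resolve the identity functor of $\B$ by means of Demazure functors. This gives smoothness, and it bounds the dimension of Hochschild homology by $|W|$ times the rank of $\C(\g,k)$, where $W$ is the Weyl group. The Weyl character formula produces exactly that many simple central objects receiving a map from $I(\un)$, and they are distinguished by their monodromy. A duality in the center (\S\ref{duality}) then forces $I(\un)$ to be their direct sum, up to shifts. The argument is completed in \S\ref{pf4}.

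\subsection{Earlier work}
Theories for tori were outlined by Freed, Hopkins, Lurie and Teleman \cite{FHLT}. Henriques \cite{He} proposed a category of representations of the based loop group as the value on a point and computed its center; this belongs to the analytic setting of conformal nets \cite{BDH}. Freed, Scheimbauer and Teleman \cite{FST} extend Reshetikhin--Turaev theories to points by adjoining new objects to the $3$-category of fusion categories. Freed and Teleman \cite{FT} proved that in the semisimple setting a nonzero topological boundary condition forces the Witt class to be trivial. Our results show that this fails for dg categories. We know of no earlier example of a fully dualizable monoidal dg category whose center is semisimple with nontrivial Witt class. For Witt classes of non-semisimple abelian categories see \cite{OU}. The rigidity arguments of \cite{De} have been taken much further in \cite{EP,Mc}, in a direction that we do not use.

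Several ideas below have earlier sources. Heisenberg groupoids of abelian varieties occur in \cite{Po}. The category $\A_{\g,k}$ was suggested by the topological twist of the Kazama--Suzuki models \cite{KS}. For $\mathfrak{sl}_2$ it should be compared with \cite{KT,DRR}, and quantum Borel categories are studied as flag varieties in \cite{NP}. The weights used in \S\ref{resolution} are those of Steinberg \cite{St}, and their Demazure modules appear in the work of Samokhin and van der Kallen \cite{SK} on classical flag varieties. Proposition \ref{cy} adapts the proof of Radford's formula in \cite{ENO}, and \S\ref{pf2} follows the plan of \cite{DSS}.

\section{The categories $\A$ and $Z(\A)$}\label{centers}
\subsection{Saturated categories}
Let $\X$ be a compactly generated dg category. It is \emph{proper} if $\RHom$ between compact objects is a perfect $R$-module. It is \emph{smooth} if the identity is compact in $\Fun(\X,\X)$. We call it \emph{saturated} if it is both. A functor is \emph{finite} if it preserves compact objects, or equivalently if its right adjoint preserves colimits.

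We use the following standard facts (see \cite{TV}). If $\X,\Y$ are saturated, then so are $\X\ot\Y$ and $\Fun(\X,\Y)$. The compact objects of $\Fun(\X,\Y)$ are the finite functors, and these have finite left and right adjoints. A saturated category has a Serre functor, which is an equivalence.

\subsection{Rigid categories}
A compactly generated monoidal dg category $\A$ is \emph{rigid} if $\un$ is compact and compact objects have left and right duals. Let $m:\A\ot\A\to\A$ be the product, let $m^r$ be its right adjoint, and put $\epsilon=\RHom(\un,-)$. We need the following from \cite[Ch.~1, \S9]{GR}.
\begin{itemize}
\item[(R1)] $\A$ is rigid if and only if $\un$ is compact and $m^r$ is a colimit-preserving bimodule functor. In that case, every colimit-preserving adjoint of an $\A$-module functor is a module functor.
\end{itemize}
For rigid $\A$ we also have:
\begin{itemize}
\item[(R2)] $\epsilon m$ and $m^r(\un)$ are the evaluation and coevaluation of a self-duality of $\A$. Hence composition with $\id\ot\epsilon$ identifies right module functors $\Y\to\X\ot\A$ with functors $\Y\to\X$.
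\item[(R3)] A compactly generated $\A$-module is dualizable over $\A$.
\item[(R4)] The right adjoint of $\X\ot\Y\to\X\ot_\A\Y$ is conservative and preserves colimits.
\end{itemize}

Put $\A^e=\A\ot\A^{\rev}$. The center is $Z(\A)=\Fun_{\A^e}(\A,\A)$. By (R3), the functor $\Fun_{\A^e}(\A,-)$ commutes with colimits and with tensoring by dg categories. So the formation of the center commutes with tensor products of rigid categories and with extension of scalars.

To give a braided functor $\G\to Z(\B)$ is to make $\B$ a left $\G$-module in monoidal dg categories \cite[\S5.3.1]{Lu2}. If $\E$ is a right module of the same kind, then $\E\ot_\G\B$ is monoidal. If all three categories are rigid, then so is $\E\ot_\G\B$, since by (R4) it is compactly generated by dualizable objects and has a compact unit.

\subsection{Induction to the center}
Let $\A$ be rigid. For $a\in\A$, let $f_a:\A\ot\A\to\A$ be the bimodule functor $x\boxtimes y\mapsto x\ot a\ot y$. The forgetful functor $U:Z(\A)\to\A$ is precomposition with $m$. It is conservative, and its left adjoint is
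\begin{equation}\label{ind}
I(a)=f_a\circ m^r.
\end{equation}
So $I$ takes compact generators of $\A$ to compact generators of $Z(\A)$. For dualizable $z\in Z(\A)$ we have $I(Uz)\cong z\ot I(\un)$.

\begin{defn}
We say that $\A$ is \emph{separable} if the counit $I(\un)=mm^r\to\un$ has a section in $Z(\A)$.
\end{defn}

\begin{lem}\label{sep}
If $\A$ is rigid and $Z(\A)\cong\M_R$ for a braided fusion category $\M$, then $\A$ is separable.
\end{lem}
\begin{proof}
The counit is adjoint to $\id_\un$, so it is nonzero. In $\M_R$ every nonzero map to $\un$ has a section.
\end{proof}

\begin{lem}\label{hh}
Suppose that the double dual functor of $\A$ is isomorphic to the identity. Then $\RHom(I(\un),I(\un))$ is isomorphic to the Hochschild homology $HH_*(\A)$.
\end{lem}
\begin{proof}
The left side is $\epsilon m(m^r(\un))$. The right side is the trace of the identity functor. By (R2) this is $\epsilon m\sigma(m^r(\un))$, where $\sigma$ swaps the two factors. For compact $a$, we have $\epsilon(a\ot b)=\RHom(a^*,b)$ and $\epsilon(b\ot a)=\RHom({}^*a,b)$. So the hypothesis gives $\epsilon m\sigma\cong\epsilon m$.
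\end{proof}

\subsection{Duality in $Z(\A)$}\label{duality}
For the rest of this section, $\A$ is a saturated rigid category over $\CC$.

\begin{prop}\label{cy}
There are isomorphisms $\Hom(z,I(\un))\cong\Hom(I(\un),z)^*$, functorial in $z\in Z(\A)$.
\end{prop}
\begin{proof}
Let $S$ be the Serre functor and put $\Omega=S(\un)$. For compact $a,b$ we have
$$\Hom(a,b)^*=\Hom(\un,b\ot a^*)^*=\Hom(b\ot a^*,\Omega)=\Hom(b,\Omega\ot a^{**}).$$
Thus $S(a)=\Omega\ot a^{**}$, and so $\Omega$ is invertible.

The functor $m$ has a left adjoint $m^l$, which is a bimodule functor by (R1). Hence $U$ has the right adjoint $I'(a)=f_a\circ m^l$. By (R2), the functor
$$\Theta:\Fun_{\A^e}(\A,\A\ot\A)\to\A,\qquad \Psi\mapsto(\id\ot\epsilon)\Psi(\un)$$
is an equivalence, and $\Theta(m^r)=\un$. The right adjoint of $\id\ot\epsilon$ is $a\mapsto a\boxtimes\Omega$. So $\Hom(\Theta(m^l),a)=\Hom(\un,a\ot\Omega)$, that is, $\Theta(m^l)=\Omega^{-1}$.

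Let $r$ be the bimodule endofunctor $x\boxtimes y\mapsto(x\ot\Omega)\boxtimes y$. Then $\Theta(rm^l)=\Theta(m^l)\ot\Omega=\un$, so $m^r\cong rm^l$. Hence $I(\un)\cong f_\un rm^l=f_\Omega m^l=I'(\Omega)$. It follows that
$$\Hom(z,I(\un))=\Hom(Uz,\Omega)=\Hom(\un,Uz)^*=\Hom(I(\un),z)^*.\qedhere$$
\end{proof}

\subsection{Recognizing the center}
Let $\X$ be a semisimple ribbon category, possibly with infinitely many simple objects. For simple $Y\in\X$, let $s_Y(X)$ be the scalar by which a loop labeled by $X$ acts when it encircles $Y$. In other words, $s_Y(X)$ is the partial trace over $X$ of the double braiding of $Y\ot X$.

\begin{prop}\label{recog}
Suppose that the double dual functor of $\A$ is isomorphic to the identity. Let $F:\X\to Z(\A)$ be a braided functor such that:
\begin{itemize}
\item[(i)] the objects $UF(Y)$, for simple $Y$, are indecomposable and generate $\A$;
\item[(ii)] there are simple objects $Y_1=\un,Y_2,\dots,Y_N$, with $N\geq\dim HH_*(\A)$, such that the functions $s_{Y_j}$ are distinct and $\RHom(\un,UF(Y_j))\neq0$ for all $j$.
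\end{itemize}
Then $\A$ is separable, we have $\RHom(\un,\un)=\CC$ in $Z(\A)$, and the objects $F(Y)$ are compact generators of $Z(\A)$. Moreover, for simple $Y$:
\begin{itemize}
\item[(a)] if $s_Y\neq s_\un$, then $\RHom(\un,F(Y))=0$;
\item[(b)] if $s_Y=s_\un$ and $\RHom(\un,UF(Y))\neq0$, then $F(Y)$ is a shift of $\un$.
\end{itemize}
\end{prop}
\begin{proof}
Encircling by $F(X)$ is an endomorphism $h_X$ of the identity functor of the homotopy category of $Z(\A)$. It commutes with shifts and acts on $F(Y)$ by $s_Y(X)$. This gives (a).

Put $H=\Ext^*(I(\un),I(\un))$. By Lemma \ref{hh}, $\dim H\leq N$. The elements $h_X$ generate a commutative subalgebra $H'\subset H$ in degree $0$. On the nonzero space $\Ext^*(I(\un),F(Y_j))$, the element $h_X$ acts by $s_{Y_j}(X)$. So $H'$ has $N$ distinct characters, and therefore $H=H'=\CC^N$. Thus
$$I(\un)=J_1\oplus\dots\oplus J_N,\qquad\RHom(J_i,J_j)=\delta_{ij}\CC,$$
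where $h_X$ acts on $J_j$ by $s_{Y_j}(X)$.

We claim that every nonzero map $g:J_j\to z$ has a left inverse. By the Yoneda lemma, the pairing in Proposition \ref{cy} has the form $(f,g)\mapsto t(fg)$ for a linear form $t$ on $H$. So there is an $f:z\to I(\un)$ with $fg\neq0$. Since $\Hom(J_j,I(\un))$ is spanned by the inclusion, the claim follows.

Now let $Y$ be simple with $s_Y=s_{Y_j}$ and $\RHom(\un,UF(Y))\neq0$. There is a nonzero map from $I(\un)$ to a shift of $F(Y)$, and it vanishes on $J_i$ for $i\neq j$. So $J_j$ is a summand of this shift. But $F(Y)$ is indecomposable, by (i) and the conservativity of $U$. Hence $J_j$ is a shift of $F(Y)$.

Taking $Y=Y_j$, we see that $I(\un)$ is a sum of shifts of the $F(Y_j)$. The counit restricts to an isomorphism $J_1\cong\un$. So $\A$ is separable, $\un$ is compact in $Z(\A)$, and $\RHom(\un,\un)=\CC$. We also get (b). Finally, $Z(\A)$ is generated by the objects $I(UF(Y))=F(Y)\ot I(\un)$, and hence by the image of $F$. The $F(Y)$ are compact because they are dualizable.
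\end{proof}

\section{Modules over derived fusion categories}
\subsection{Finiteness}
\begin{lem}\label{closure}
Let $\A$ be a derived fusion category and let $\X$ be an $\A$-bimodule which is saturated as a dg category. Then $\A\ot_{\A^e}\X$ and $\Fun_{\A^e}(\A,\X)$ are saturated. An object of the latter is compact if and only if its image in $\X$ is compact.
\end{lem}
\begin{proof}
Let $\Y$ be either of the two categories. All iterated adjoints of $m$ exist and are bimodule functors. So $m$ and $m^r$ induce functors $\alpha:\X\to\Y$ and $\beta:\Y\to\X$, where $\alpha$ is left adjoint to $\beta$ and $\beta$ has a colimit-preserving right adjoint. In the second case, $\beta$ is the forgetful functor. Both functors preserve compact objects, and by separability $\id_\Y$ is a retract of $\alpha\beta$.

It follows that $\Y$ is generated by the compact objects $\alpha(x)$, for $x$ compact, and that $y$ is compact if and only if $\beta(y)$ is. The equality $\RHom(\alpha x,\alpha x')=\RHom(x,\beta\alpha x')$ gives properness. The identity of $\X$ lies in the thick closure of the functors $\RHom(x,-)\ot x'$, with $x,x'$ compact. So $\alpha\beta$, and hence $\id_\Y$, lies in the thick closure of the functors $\RHom(\alpha x,-)\ot\alpha x'$. This gives smoothness.
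\end{proof}

\subsection{Proof of Theorem \ref{Main2}}\label{pf2}
Inside the Morita $(\infty,3)$-category \cite{JS}, consider the derived fusion categories, the saturated bimodules between them, the finite bimodule functors, and all their transformations. These are closed under tensor products. They are closed under composition by Lemma \ref{closure} and (R1), since $\X\ot_\A\Y=\A\ot_{\A^e}(\X\ot\Y)$. They include the regular module. So it is enough to find duals and adjoints within this subcategory.

The dual of $\A$ is $\A^{\rev}$, with evaluation and coevaluation given by the saturated bimodule $\A$. A finite bimodule functor has finite adjoints on both sides, and these are bimodule functors by (R1).

Let $\X$ be a saturated $(\A,\B)$-bimodule. By (R3), it has the adjoint $\X'=\Fun_\A(\X,\A)$ in the Morita category. For a saturated $\A$-module $\Y$, apply Lemma \ref{closure} to $\Fun(\X,\Y)$. We see that $\Fun_\A(\X,\Y)$ is saturated and that its compact objects are the finite module functors. In particular, $\X'$ is saturated. The counit $\X\ot_\B\X'\to\A$ takes the compact generators $x\boxtimes f$ to the compact objects $f(x)$. The unit $\B\to\X'\ot_\A\X=\Fun_\A(\X,\X)$ takes a compact object $b$ to the finite functor $-\ot b$. So the unit and the counit are finite. Exchanging the roles of $\A$ and $\B$ gives the adjoint on the other side. \qed

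\subsection{Witt equivalence}\label{witt}
A finite semisimple module over a multifusion category over $\CC$ is the category of modules over a separable algebra \cite{DSS}. Hence the passage from $\M$ to $\M_R$ commutes with relative tensor products and with categories of module functors. In particular, $Z(\E_R)=Z(\E)_R$ for a fusion category $\E$, and $\E_R$ is a derived fusion category.

\begin{prop}\label{wittprop}
Let $\M$ and $\N$ be Witt equivalent. If $\N_R$ is the center of a derived fusion category $\B$ over $R$, then $\M_R$ is also the center of a derived fusion category over $R$.
\end{prop}
\begin{proof}
Choose a fusion category $\E$ with $Z(\E)\cong\M\boxtimes\N^{\rev}$, and put $\A=\E_R\ot_{\N_R}\B$. This category is rigid, it is saturated by Lemma \ref{closure}, and it comes with a braided functor $\M_R\to Z(\A)$. By Lemma \ref{sep}, it is enough to show that this functor is an equivalence.

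The $\B$-bimodules form a monoidal category under $\ot_\B$, and $\N_R$ is the category of endomorphisms of its unit. So $\Y\mapsto\Y\ot_{\N_R}\B$ is a monoidal functor from $\N_R$-modules to $\B$-bimodules \cite[\S4.8.5]{Lu2}. Its right adjoint is $\Fun_{\B^e}(\B,-)$, and by (R3)
$$\Fun_{\B^e}(\B,\Y\ot_{\N_R}\B)=\Y\ot_{\N_R}Z(\B)=\Y.$$
Hence this monoidal functor induces equivalences on functor categories. It takes the algebra $\E_R$ to $\A$. Computing $Z(\A)$ with the bar resolution of $\A$ relative to $\B$, we get
$$Z(\A)=\Tot\Fun_{\B^e}(\A^{\ot_\B\bullet},\A)=\Tot\Fun_{\N_R}(\E_R^{\ot_{\N_R}\bullet},\E_R).$$
The right side is the category of endofunctors of $\E_R$ as a module over $(\E\boxtimes_\N\E^{\rev})_R$. It is therefore $\M'_R$, where $\M'$ is the ordinary center of $\E$ relative to $\N$. By \cite{La}, $\M'$ is the centralizer of $\N^{\rev}$ in $Z(\E)$, which is $\M$. These identifications commute with the action of $\M_R$ and preserve the identity functor. So the given functor is an equivalence.
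\end{proof}

\section{Heisenberg categories on elliptic curves}\label{heis}
\subsection{The biextension}
Let $\Gamma,b,K,q$ be as in Theorem \ref{Main3}. Put $E=\CC/\Gamma$ and $\mathbf e(t)=e^{2\pi it}$. Let $P$ be the smooth line bundle on $E\times E$ whose sections are the functions on $\CC^2$ with
$$s(x+\gamma,y+\gamma')=\mathbf e(b(\gamma,y))\,s(x,y)\qquad(\gamma,\gamma'\in\Gamma).$$
It has the unitary connection $d-2\pi i\,b(x,dy)$, whose curvature is of type $(1,1)$. So $P$ is holomorphic, hence algebraic. Multiplication of functions gives horizontal isomorphisms $P_{x,y}\ot P_{x',y}\cong P_{x+x',y}$ and $P_{x,y}\ot P_{x,y'}\cong P_{x,y+y'}$. These make $P$ a biextension.

For $z\in\CC$, the bundles $P_{z,\cdot}$ and $P_{\cdot,z}$ on $E$ are flat and unitary. Their pullbacks to $\CC$ have the horizontal sections $\mathbf e(b(z,y))$ and $1$. So the horizontal map $P_{z,y}\to P_{y,z}$ which is the identity at $y=0$ is multiplication by $\mathbf e(-b(z,y))$. It descends to $E$ if and only if $z\in K$. In that case we denote it by $c_z$. Its value at $y=z$ is $q(z)$.

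It follows that $Q_{y,z}=P_{y,z}\ot P_{z,y}^{-1}$ is the pullback of the Poincar\'e bundle along an isogeny with kernel $K$. The direct image of the Poincar\'e bundle is a skyscraper at the origin in degree $1$ \cite[\S13]{Mu}. By flat base change,
\begin{equation}\label{poinc}
\mathrm{pr}_{2*}Q\cong\cO_K[-1].
\end{equation}

\subsection{The category $\cH_\Gamma$}
The rule $(x,L)(y,L')=(x+y,L\ot L'\ot P_{x,y})$ makes $E\times B\mathbb G_m$ a group stack. It is a central extension of $E$ by $B\mathbb G_m$. Under convolution, its category of quasi-coherent complexes is a product of monoidal categories, one for each character of $\mathbb G_m$. The corresponding central idempotents are the analogues of Heisenberg idempotents. One of the factors of weight $\pm1$ is $\QCoh(E)$ with the product
$$a*a'=\mu_*\big((a\boxtimes a')\ot P\big),$$
where $\mu$ is the addition map. We define $\cH_\Gamma$ to be this factor. It is saturated, its unit is the skyscraper $\delta_0$, and every $\delta_x$ is invertible. After trivializing the canonical bundle of $E$, we have $m^r(a)=\mu^*a\ot P^{-1}[1]$.

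\begin{lem}
The category $\cH_\Gamma$ is rigid.
\end{lem}
\begin{proof}
Fix a compact object $a'$. The cone of the canonical map $a*m^r(a')\to m^r(a*a')$ is a finite functor of $a$, so it is given by a perfect kernel on $E^3$. It vanishes for $a=\delta_x$, since $\delta_x$ is invertible. Thus all fibers of the kernel vanish, and the kernel is zero. The same holds on the other side. Now apply (R1).
\end{proof}

\subsection{Proof of Theorem \ref{Main3}}
For $z\in K$, the isomorphism $c_z$ respects the biextension structure. It therefore makes $z$ a central element of the group stack. This gives an invertible object $e_z\in Z(\cH_\Gamma)$ with $U(e_z)=\delta_z$ and self-braiding $q(z)$.

Let us compute $UI(a)$ from (\ref{ind}). The object $m^r(\delta_0)$ is the line bundle $P_{x,-x}^{-1}[1]$ on the antidiagonal. So $UI(a)$ is the direct image under $(x,y)\mapsto y$ of
$$a_y\ot P_{x,y}\ot P_{x+y,-x}\ot P_{x,-x}^{-1}[1]\cong a_y\ot Q_{x,y}[1].$$
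By (\ref{poinc}), we get $UI(a)\cong a\ot\cO_K$.

Let $L$ be a line bundle on $E$. Nonzero maps $L\to\delta_z$ give a map $I(L)\to\bigoplus_{z\in K}e_z$. After applying $U$, this is an endomorphism of $\bigoplus\delta_z$ with nonzero component in each $\delta_z$. So it is an isomorphism. Since line bundles generate $\QCoh(E)$, the $e_z$ are compact generators of the center. Moreover,
$$\bigoplus_{z\in K}\RHom(e_z,e_{z'})=\RHom(L,\delta_{z'})=\CC.$$
Hence the finite sums of the $e_z$ form an ordinary pointed braided category whose derived category is $Z(\cH_\Gamma)$. Its group of invertible objects is $K$ and its quadratic form is $q$. Separability follows from Lemma \ref{sep}. \qed

\section{The category $\B$}\label{flag}
\subsection{Quantum groups}
Let $\zeta=e^{\pi i/d\kappa}$, where $d$ is the lacing number of $\g$. Let $\rep G$ be the category of finite-dimensional $\Lambda$-graded weight modules over Lusztig's divided power quantum group at $\zeta$. Let $\rep B$ and $\rep P_i$ be the analogous categories for the negative Borel subalgebra and for the minimal parabolic subalgebras containing it. The ind-completions $\G,\B,\cP_i$ of their bounded derived categories are rigid. Let $p^*:\G\to\B$ and $p_i^*:\cP_i\to\B$ be the restriction functors. Their right adjoints $p_*$ and $p_{i*}$ are bimodule functors by (R1).

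Let $\CC_\lambda$ be the one-dimensional $B$-module of weight $\lambda$. It extends to $P_i$ if $\langle\lambda,\alpha_i^\vee\rangle=0$. Let $\omega_i$ be the fundamental weights, $\rho$ their sum, and $\partial_i$ the Demazure operators on characters. Put $M=\kappa Q^\vee$ and $\C=\C(\g,k)$. We use the following known results.

\begin{itemize}
\item[(Q1)] (\cite{APW,An,RH}) The functor $p_{i*}$ takes a finite-dimensional module to a complex with finite-dimensional cohomology in degrees $0$ and $1$, and it acts on characters by $\partial_i$. The complex $p_{i*}\CC_\lambda$ lies in degree $0$ if $\langle\lambda,\alpha_i^\vee\rangle\geq0$, and it is zero if $\langle\lambda,\alpha_i^\vee\rangle=-1$. For dominant $\lambda$, $p_*\CC_\lambda$ is the dual Weyl module $\nabla(\lambda)$ in degree $0$.

\item[(Q2)] (\cite{Ka}, see also \cite{RH}) For dominant $\lambda$ and $w\in W$, let $\nabla_w(\lambda)$ be the quotient of $\nabla(\lambda)$ dual to the $B$-submodule of $\nabla(\lambda)^*$ generated by the weight space $-w\lambda$. Then $\nabla_1(\lambda)=\CC_\lambda$ and $\nabla_{w_0}(\lambda)=\nabla(\lambda)$. If $s_iw>w$, then $\nabla_{s_iw}(\lambda)$ is a quotient of $\nabla(\lambda)$ as a $P_i$-module, it surjects onto $\nabla_w(\lambda)$, and $\ch\nabla_{s_iw}(\lambda)=\partial_i\ch\nabla_w(\lambda)$. These statements hold at any specialization, since Demazure modules are spanned by subsets of the global basis.

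\item[(Q3)] (\cite{AP}, \cite[\S3.3]{BK}) The tilting modules form a ribbon subcategory $\mathrm{Tilt}\subset\rep G$, and $K^b(\mathrm{Tilt})\cong D^b(\rep G)$. Its quotient by negligible morphisms is the modular category $\C$. We thus get a braided functor $\Phi:\G\to\C_\CC$. The simple objects $V_\mu$ of $\C$ are indexed by the weights in the open fundamental alcove for the dot action of $W\ltimes M$. For such $\mu$ and $w\in W\ltimes M$, the functor $\Phi$ takes the class with Weyl character $\chi(w\cdot\mu)$ to $\mathrm{sgn}(w)[V_\mu]$.
\end{itemize}

Since $p_*\un=\un$ and $p_{i*}\un=\un$, the functors $p^*$ and $p_i^*$ are fully faithful.

We write the $R$-matrix with raising operators in the first factor and lowering operators in the second. It then gives each $V\in\rep G$ a half-braiding with all of $\rep B$. Each $\CC_\lambda$ also has a half-braiding, which multiplies vectors of weight $\mu$ by $e^{-\pi i(\lambda,\mu)/\kappa}$. On $\CC_\lambda\ot V$ this is inverse to the previous one. So we get a braided functor
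\begin{equation}\label{central}
\rep G\boxtimes\T\to Z(\rep B),
\end{equation}
where $\T$ is the category of finite-dimensional $\Lambda$-graded vector spaces with the braiding $e^{-\pi i(\lambda,\mu)/\kappa}$.

\subsection{Demazure functors}
We regard $\B$ as a left $\G$-module. Put $T_\lambda=-\ot\CC_\lambda$ and $D_i=p_i^*p_{i*}$, and let $N_i$ be the cone of the counit $D_i\to\id$. For a word $\x=(i_1,\dots,i_n)$, put $D_\x=D_{i_1}\cdots D_{i_n}$. All these functors are $\G$-linear.

\begin{lem}\label{gen}
The $\G$-module $\B$ is generated by the $\CC_\lambda$ with $\lambda$ dominant. Hence $p_*$ is finite.
\end{lem}
\begin{proof}
The objects $\CC_\lambda$, $\lambda\in\Lambda$, generate $\B$. Write $\lambda=w\lambda^+$ with $\lambda^+$ dominant. Suppose that $\langle\lambda^+,\alpha_i^\vee\rangle\geq2$ for some $i$, and put $\mu=\lambda^+-\omega_i$. Then $|\mu|<|\lambda|$. If $\nu\neq\omega_i$ is a weight of $\nabla(\omega_i)$, then $(\mu,\nu)<(\mu,\omega_i)$ and $|\nu|\leq|\omega_i|$. So $\nabla(\omega_i)\ot\CC_{w\mu}$ has the weight $\lambda$ with multiplicity one, and all its other weights are shorter.

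By induction on $|\lambda|$, finitely many $\CC_\lambda$ generate $\B$ over $\G$. The autoequivalence $T_{n\rho}$ makes them all dominant for large $n$. The last assertion now follows from (Q1).
\end{proof}

\begin{lem}\label{rankone}
If $\langle\theta,\alpha_i^\vee\rangle=0$, then $T_\theta N_i\cong N_iT_\theta N_i$. If $\langle\theta,\alpha_i^\vee\rangle=1$, then $T_\theta N_i\cong D_iT_\theta N_i$.
\end{lem}
\begin{proof}
Consider the subcategories $\cP_i$ and $\cP_i\ot\CC_{-\omega_i}$ of $\B$. They contain the $\CC_\lambda$ with $\langle\lambda,\alpha_i^\vee\rangle\in\{0,-1\}$. Tensoring repeatedly with the two-dimensional module $p_{i*}\CC_{\omega_i}$ shows that they generate $\B$. The functor $N_i$ kills the first subcategory. By (Q1), $p_{i*}$ kills the second, so $N_i$ is the identity there. Hence $N_i$ takes values in $\cP_i\ot\CC_{-\omega_i}$. So $T_\theta N_i$ takes values in $\cP_i\ot\CC_{-\omega_i}$ in the first case, and in $\cP_i$ in the second.
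\end{proof}

\begin{lem}\label{dem}
Let $\x$ be a reduced word for $w\in W$.
\begin{itemize}
\item[(a)] For dominant $\lambda$, we have $D_\x\CC_\lambda\cong\nabla_w(\lambda)$.
\item[(b)] If $ws_i<w$, then $D_\x N_i=0$.
\item[(c)] If $w=w_0$, then $D_\x\cong p^*p_*$ as $\G$-linear functors.
\end{itemize}
\end{lem}
\begin{proof}
Fix a dominant $\lambda$ and drop it from the notation. If $s_iv<v$, then $\nabla_v$ is a $P_i$-module, so $D_i\nabla_v=\nabla_v$.

Suppose that $s_iv>v$. Since $\nabla_v$ is a quotient of the $P_i$-module $\nabla$, (Q1) shows that $D_i\nabla_v$ lies in degree $0$. By (Q2), it has the same character as $\nabla_{s_iv}$. The surjection $\nabla_{s_iv}\to\nabla_v$ induces a map of $P_i$-modules $\nabla_{s_iv}\to D_i\nabla_v$. Suppose its kernel is nonzero. Then the kernel contains the $B$-socle of $\nabla_{s_iv}$, which is the weight space $s_iv\lambda$. Being a $P_i$-module, it also contains the one-dimensional weight space $v\lambda$. But this weight space survives in $\nabla_v$, a contradiction. So the map is an isomorphism.

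Thus for any word $\mathbf y$, the map $\nabla=D_{\mathbf y}\nabla\to D_{\mathbf y}\CC_\lambda$ is the quotient map onto $\nabla_v$, where $v$ is the Demazure product of $\mathbf y$. This proves (a). It also shows that the map $D_\x D_i\to D_\x$ in case (b), and the map $p^*p_*=D_\x p^*p_*\to D_\x$ in case (c), are isomorphisms on $\CC_\lambda$. Both maps are $\G$-linear, so they are isomorphisms by Lemma \ref{gen}.
\end{proof}

\subsection{A resolution of the identity}\label{resolution}
Let us call a $\G$-linear functor \emph{good} if it is finite and has a left adjoint. Good functors are closed under composition and cones. The functors $T_\lambda$, $p_*$ and $p_{i*}$ are good. So is $p_i^*$, whose left adjoint takes a compact object $X$ to ${}^*(p_{i*}(X^*))$. Hence $D_i$ and $N_i$ are good. For $w\in W$, put
$$\theta_w=\sum_{i:\,ws_i>w}\omega_i,\qquad E_w=\nabla_w(\theta_w).$$

\begin{prop}\label{res}
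The identity of $\B$ is obtained by finitely many shifts and cones, in the category of $\G$-linear functors, from functors of the form $X\mapsto p^*H(X)\ot E_w$, where $w\in W$ and $H:\B\to\G$ is good.
\end{prop}
\begin{proof}
Let $\mathcal I$ be the class of functors obtained in this way. It is stable under precomposition with good endofunctors. We show by descending induction on length that $D_\x\in\mathcal I$ for every reduced word $\x$. The empty word then gives the proposition.

Let $\x$ be a reduced word for $w$, and put $\theta=\theta_w$. Fix a reduced word $\x_0=(j_1,\dots,j_n)$ for $w_0$. The counits give maps
$$D_{j_1}D_{j_2}\cdots D_{j_n}\to D_{j_2}\cdots D_{j_n}\to\dots\to D_{j_n}\to\id,$$
whose cones have the form $N_jH'$ with $H'$ good. Apply $D_\x T_\theta$ to this sequence. By Lemma \ref{dem}(a) and (c), the first term becomes $X\mapsto p^*p_*X\ot E_w$, which lies in $\mathcal I$.

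The cones become $D_\x T_\theta N_jH'$. If $ws_j<w$, then $\langle\theta,\alpha_j^\vee\rangle=0$, so this functor is zero by Lemmas \ref{rankone} and \ref{dem}(b). If $ws_j>w$, then $\langle\theta,\alpha_j^\vee\rangle=1$, so by Lemma \ref{rankone} it is isomorphic to $D_\x D_j\circ(T_\theta N_jH')$. This lies in $\mathcal I$ by induction, since $(\x,j)$ is a longer reduced word.

Hence the last term $D_\x T_\theta$ lies in $\mathcal I$. Precomposing with $T_{-\theta}$, we get $D_\x\in\mathcal I$.
\end{proof}

\section{The category $\A_{\g,k}$}
Put $\A=\A_{\g,k}=\C_\CC\ot_\G\B$, where $\G$ acts through $\Phi$ and (\ref{central}). This is a rigid monoidal category with a braided functor
$$F:\C\boxtimes\T\to Z(\A).$$
Let $\cO(\lambda)\in\A$ be the image of $\CC_\lambda$. The objects $UF(V\boxtimes\CC_\lambda)=V\ot\cO(\lambda)$ generate $\A$.

\subsection{Smoothness and Hochschild homology}
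By (R1), the adjoints of a good functor are $\G$-linear, so they can be base changed along $\Phi$. Applying this to $p^*$ and $p_*$, we see that $\C_\CC\to\A$ is fully faithful, that its right adjoint is finite, and that
\begin{equation}\label{bwb}
\RHom_\A(\un,V\ot\cO(\lambda))=\RHom_{\C_\CC}(\un,V\ot\Phi(p_*\CC_\lambda))\qquad(V\in\C).
\end{equation}
Let $N$ be $|W|$ times the number of simple objects of $\C$.

\begin{prop}\label{sat}
The category $\A$ is saturated, and $\dim HH_*(\A)\leq N$.
\end{prop}
\begin{proof}
Properness follows from rigidity and (\ref{bwb}), since $p_*$ is finite. By base change in Proposition \ref{res}, the identity of $\A$ is obtained by finitely many shifts and cones from functors
$$\A\xrightarrow{\ H\ }\C_\CC\xrightarrow{\ -\ot E_w\ }\A,$$
where $H$ is finite and has a left adjoint $H^l$. Such a functor is $\bigoplus_\mu\RHom(H^l(V_\mu),-)\ot(V_\mu\ot E_w)$, and the objects $H^l(V_\mu)$ are compact. So $\A$ is smooth.

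Hochschild homology is additive on exact triangles of finite functors. Hence the identity of $HH_*(\A)$ is a signed sum of maps, each of which factors through one of the $|W|$ maps $HH_*(\C_\CC)\to HH_*(\A)$ induced by the $E_w$. The dimension of $HH_*(\C_\CC)$ is the number of simple objects of $\C$, which gives the bound.
\end{proof}

\begin{lem}\label{piv}
The double dual functor of $\A$ is isomorphic to the identity.
\end{lem}
\begin{proof}
The category $\A$ is the colimit of the simplicial diagram $\C_\CC\ot\G^{\ot\bullet}\ot\B$ of rigid categories and monoidal functors. Duality is natural for monoidal functors, because the space of duality data of an object is contractible \cite[\S4.6.1]{Lu2}. So the double dual of $\A$ is the colimit of the double duals of the terms.

The diagram is obtained from the diagram of ordinary categories $\C\times\mathrm{Tilt}^\bullet\times\rep B$ by universally making all functors multilinear and exact. The element $K_{2\rho}$ of the quantum group gives pivotal structures on $\mathrm{Tilt}$, $\C$ and $\rep B$. The quotient and restriction functors preserve them, and therefore so do all functors in the ordinary diagram. This trivializes the double dual on the whole diagram, and hence on its colimit.
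\end{proof}

\subsection{The center over $\CC$}
\begin{prop}\label{Zgraded}
The category $\A$ is a derived fusion category, and the objects $F(V_\mu\boxtimes\CC_\lambda)$ are compact generators of $Z(\A)$. There is a homomorphism $\ell:M\to\Z$ with $F(\CC_\lambda)\cong\un[2\ell(\lambda)]$ for $\lambda\in M$. Moreover,
$$\RHom\big(F(V_\mu\boxtimes\CC_\lambda),F(V_{\mu'}\boxtimes\CC_{\lambda'})\big)=\begin{cases}\CC[2\ell(\lambda'-\lambda)]&\text{if }\mu=\mu'\text{ and }\lambda'-\lambda\in M,\\0&\text{otherwise.}\end{cases}$$
\end{prop}
\begin{proof}
We apply Proposition \ref{recog} to $\X=\C\boxtimes\T$, using Proposition \ref{sat} and Lemma \ref{piv}. Condition (i) holds because $\C_\CC\to\A$ is fully faithful and the $\cO(\lambda)$ are invertible.

The category $\C$ is modular, and the radical of the double braiding of $\T$ is $M$. So for $Y=V_\mu\boxtimes\CC_\lambda$, the function $s_Y$ determines, and is determined by, $\mu$ and the class of $\lambda$ modulo $M$.

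By Lemma \ref{dem}(c) and the Demazure form of Weyl's character formula, the character of $p_*\CC_\lambda$ is $\chi(\lambda)$ for every $\lambda\in\Lambda$. So (\ref{bwb}) and (Q3) give the Euler characteristic
\begin{equation}\label{euler}
\sum_n(-1)^n\dim\Ext^n_\A\big(\un,V_\mu^*\ot\cO(w\cdot\mu)\big)=\mathrm{sgn}(w)\qquad(w\in W\ltimes M).
\end{equation}
The group $W\ltimes M$ acts freely on regular weights, with the alcove as a fundamental domain. So the $N$ weights $w\cdot\mu$, for $w\in W$ and $\mu$ in the alcove, are distinct modulo $M$. Hence the objects $V_\mu^*\boxtimes\CC_{w\cdot\mu}$ satisfy condition (ii).

For $\lambda\in M$, apply (\ref{euler}) with $\mu=0$ and with $w$ the translation by $\lambda$, which has sign $1$. By Proposition \ref{recog}(b), $F(\CC_\lambda)$ is a shift of $\un$, and the sign shows that the shift is even. This defines $\ell$. The last formula follows from Proposition \ref{recog}(a), after moving the first argument to the other side by duality.
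\end{proof}

\subsection{Proof of Theorem \ref{Main4}}\label{pf4}
It remains to identify the braided category $Z(\A)\ot\mathrm{Mod}_\Pi$. To avoid questions of higher coherence, we will find an ordinary braided category inside an auxiliary graded version of it.

Put $n=[\Lambda:M]$. Give $\Pi$ an extra grading, by weight, in which $u$ has weight $\pm n$. Let $\mathcal V$ be the symmetric monoidal dg category of weight-graded $\Pi$-modules. The weight shifts $\Pi\langle j\rangle$ define a symmetric monoidal functor $\Z\to\mathcal V$. We choose the sign so that $\Pi\langle n\rangle\cong\Pi[-2]$. Note that $\RHom_{\mathcal V}(\Pi,\Pi)=\CC$. Define a braided functor $F':\C\boxtimes\T\to Z(\A)\ot\mathcal V$ by
$$F'(V\boxtimes\CC_\lambda)=F(V\boxtimes\CC_\lambda)\boxtimes\Pi\langle\ell(n\lambda)\rangle.$$
Then $F'(\CC_\lambda)\cong\un$ for $\lambda\in M$. By Proposition \ref{Zgraded}, $\RHom$ between the objects $F'(V_\mu\boxtimes\CC_\lambda)$ and $F'(V_{\mu'}\boxtimes\CC_{\lambda'})$ is $\CC$ in degree $0$ if $\mu=\mu'$ and $\lambda\equiv\lambda'$ modulo $M$, and it is zero otherwise.

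So the finite sums of these objects form an ordinary braided fusion category $\M'$. It contains $\C$ and the pointed category $\Vc_K^q$, and these centralize each other. Comparing simple objects, we get $\M'\cong\C\boxtimes\Vc_K^q$.

Forgetting the weight gives a braided functor $\M'_\Pi\to Z(\A)\ot\mathrm{Mod}_\Pi$. By Proposition \ref{Zgraded}, it takes the simple objects to compact generators and is fully faithful on them. Hence it is an equivalence. \qed

\subsection{Proof of Theorem \ref{Main1}}
Let $\W_R$ be the set of Witt classes of those $\M$ for which $\M_R$ is the center of a derived fusion category over $R$. By Proposition \ref{wittprop}, every representative of a class in $\W_R$ has this property. Taking tensor products and reverses of derived fusion categories shows that $\W_R$ is a subgroup of the Witt group. Transporting the linear structure along automorphisms of $\CC$ shows that it is stable under Galois conjugation. Extension of scalars gives $\W_\CC\subset\W_\Pi$.

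For an even lattice $L$, let $[L]$ be the Witt class of the pointed category of its discriminant form. Every non-degenerate $(K,q)$ is the discriminant form of some $L$ \cite{Wa}. By Milgram's formula, its normalized Gauss sum is $e^{2\pi i\sigma/8}$, where $\sigma$ is the signature of $L$. So this sum is a fourth root of unity exactly when $L$ has even rank. The class $[L]$ does not change on passing to a sublattice of finite index. Choosing an orthogonal sublattice, we see that $[L]$ is a product of $\mathrm{rk}\,L$ classes of the form $t_a^{\pm1}$. Here $t_a$ is the class of the rank one lattice $\langle2a\rangle$, for an integer $a\geq1$.

Theorem \ref{Main3} for $\Gamma=\Z\sqrt a+\Z i\sqrt{a'}$ gives $(t_at_{a'})^{-1}\in\W_\CC$. These elements generate the group of all products of an even number of the $t_a^{\pm1}$. This proves (ii).

Now apply Theorem \ref{Main4} with $\g=\mathfrak{sl}_2$ and $k=0$. Here $\C$ is trivial, $K=\Z/4$ and $q(j)=e^{-2\pi ij^2/8}$. So $t_2^{-1}\in\W_\Pi$. Together with (ii), this shows that $\W_\Pi$ contains every pointed class. For arbitrary $\g$ and $k$, Theorem \ref{Main4} says that $\W_\Pi$ contains the product of the class of $\C(\g,k)$ with a pointed class. Hence it contains the class of $\C(\g,k)$. This proves (i). \qed

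\begin{rk}
We do not know whether $\W_\Pi$ is the whole Witt group. We have also not compared the numerical invariants of the field theories above with the Reshetikhin--Turaev invariants, nor studied their dependence on the framing.
\end{rk}

\end{document}
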